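# Best-Fit and First-Fit have random-order ratio at most 9/7

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Best-Fit and First-Fit use at most $\frac97\mathrm{OPT}+o(\mathrm{OPT})$ bins in expectation when the items arrive in uniformly random order. The previous bounds were about $\frac32-10^{-9}$ for Best-Fit and $\frac{17}{10}$ for First-Fit. We also show that the worst-case ratio of both algorithms over stationary ergodic inputs is exactly $\frac43$. Finally, we give a polynomial-time online algorithm with random-order ratio $1+\varepsilon$.

## 1. Introduction

Items with sizes in $(0,1]$ arrive one at a time and must be placed in unit bins. First-Fit (FF) uses the earliest bin in which the item fits, and Best-Fit (BF) uses the fullest. Each opens a new bin only when necessary. Both have asymptotic worst-case ratio $17/10$ [7].

To explain their much better typical behaviour, Kenyon [8] introduced the *random-order ratio*
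$$RR(\mathcal A)=\limsup_{m\to\infty}\ \sup_{I:\,\mathrm{OPT}(I)=m}\frac{\mathbb E\,\mathcal A(I_\sigma)}{m},$$
where $I_\sigma$ is the list $I$ in uniformly random order. Determining $RR(\mathrm{BF})$ is a long-standing open problem; see [5].

### Previous results

Kenyon proved $1.08\le RR(\mathrm{BF})\le 3/2$ and conjectured a value near $1.15$. The lower bound was raised to $1.10$ by Albers, Khan and Ladewig [1], to $1.144$ by Hebbar, Khan and Sreenivas [6], and to $1.1558$ by Epstein and Levin [3]. The upper bound has been improved once, to $3/2-\varepsilon$ with $\varepsilon\approx10^{-9}$ [6].

Ayyadevara, Dabas, Khan and Sreenivas [2] showed that the ratio is $1$ when all sizes exceed $1/3$. They also showed that it is at most $1.49107$ for 3-Partition instances, whose sizes lie in $(1/4,1/2]$. For First-Fit we know of no general upper bound below $17/10$. (The recent lower bound of $3/2$ in [10] concerns the *absolute* ratio and uses instances with $\mathrm{OPT}=2$.)

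Among other algorithms, Fischer [4] obtained random-order ratio $1+\varepsilon$ in exponential time. Liu and Li [9] obtained additive error $O(\sqrt n)$ when the number $n$ of items is known. For i.i.d. inputs, ratio $1+\varepsilon$ is achievable in polynomial time [2]. Whether this is possible in random order is posed as an open question in [6].

### New results

**Theorem 1.** *Let $\mathcal A$ be Best-Fit or First-Fit. Uniformly over all instances $I$,*
$$\mathbb E\,\mathcal A(I_\sigma)\le \tfrac97\,\mathrm{OPT}(I)+o(\mathrm{OPT}(I)).$$
*If no item has size in $(1/5,1/4]$, and in particular for 3-Partition instances, $9/7$ can be replaced by $5/4$.*

Thus $1.1558\le RR(\mathrm{BF})\le1.2858$. We do not determine the exact value. For stationary ergodic inputs, however, our method gives the exact answer.

**Theorem 2.** *Let $\mathcal A$ be Best-Fit or First-Fit. For every stationary ergodic sequence $X_1,X_2,\dots$ in $(0,1]$,*
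$$\limsup_{n\to\infty}\frac{\mathbb E\,\mathcal A(X_1,\dots,X_n)}{\mathbb E\,\mathrm{OPT}(X_1,\dots,X_n)}\le\frac43 .$$
*For both algorithms the constant $4/3$ is best possible.*

The last theorem answers the question from [6]. Its proof is independent of the other two.

**Theorem 3.** *For every $\varepsilon>0$ there is a deterministic polynomial-time online algorithm with random-order ratio at most $1+\varepsilon$. It does not need to know the number of items.*

### Outline

Suppose a bin with free space $\theta$ stays untouched for a long time. During that time, smaller items open no bins, and new bins are built only from items larger than $\theta$. At a suitable time scale, almost every new bin is also filled until its free space is at most $\theta$. So the algorithm behaves locally as if $\theta$ were the smallest item size and every bin were maximal (Section 3). This alone gives the bound $4/3$ (Section 4).

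With finer weights (Section 5), just one kind of bin obstructs the bound $9/7$. It holds two items that the optimum packs three to a bin, and it has no room for a third. Section 6 shows that random order produces enough compensating bins. The argument holds from an arbitrary starting packing, so we never need to know the distribution of the algorithm's state.

## 2. Conventions

Items are distinct objects, but we write $x$ for both an item and its size. For a set $S$ of items, or the items arriving in an interval $S$, we write $f(S)=\sum_{x\in S}f(x)$, and $v(S)$ is the total size. The *gap* of a bin is one minus its load.

Both algorithms place an item in the bin of highest *priority* in which it fits. FF ranks earlier bins higher. BF ranks smaller gaps higher, with ties going to the earlier bin. At any time at most one bin has load at most $1/2$. Hence
$$\text{at most }2v(U)+1\text{ bins are opened during any interval }U.\tag{1}$$

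If $S$ is a uniformly random subset of given cardinality and $0\le f\le1$, then $\operatorname{Var}f(S)\le\mathbb E f(S)$. Applying Chebyshev's inequality at finitely many quantiles and interpolating by monotonicity shows that the distribution function of a large sample is uniformly close to that of the population. The rate does not depend on the population. We call this standard step the *quantile argument*.

## 3. Most windows have a single threshold

Fix a grid $1/5\le\theta_0<\theta_1<\dots<\theta_k=1$. For $i\ge1$, let $E_i$ be the set of items with size in the open interval $(\theta_{i-1},\theta_i)$. Put $E_0=\emptyset$.

The *level* $\lambda(J)$ of an interval $J$ of arrivals is the least $i$ such that every bin that exists before $J$ and receives no item during $J$ has gap less than $\theta_i$. If $J\subseteq W$, then $\lambda(W)\le\lambda(J)$.

A bin is *$\theta$-complete* if its load exceeds $1-\theta$ and all its items, up to and including the one that took the load above $1-\theta$, have size at least $\theta$. These items form its *core*. All later items in the bin are smaller than $\theta$.

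A bin is *complete at level $i\ge1$* if it is $\theta_i$-complete. It is *complete at level $0$* if its load exceeds $1-\theta_0$.

**Lemma 1.** *Let $J$ be a final subinterval of $W$, and suppose $\lambda(J)=\lambda(W)=i$. At the end of $W$, all but at most*
$$5v(J)+5v(W\cap E_i)+1$$
*of the bins opened during $W$ are complete at level $i$.*

*Proof.* A bin whose gap is at least $\theta_i$ at the end of $W$ received an item during $J$, because $\lambda(J)=i$. At most $5v(J)$ such bins received an item larger than $\theta_0$ during $J$.

We claim that there is at most one other such bin. (A similar observation about tiny items appears in [6].) Suppose there are two, $B$ and $B'$. Let $y$ and $y'$ be the first items they receive during $J$, with $y$ arriving first. Both items have size at most $\theta_0$, and both bins always have gap at least $\theta_0$.

Since $y'$ fits in $B$, it does not open $B'$. So $B'$ existed before $J$. The item $y$ fitted in $B'$ but went to $B$, so $B$ had priority over $B'$. Adding items to $B$ preserves this priority. Hence $y'$ cannot go to $B'$, a contradiction.

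Thus all but $5v(J)+1$ bins end with gap less than $\theta_i$. This proves the case $i=0$.

For $i\ge1$, some bin $Z$ exists before $W$, is untouched during $W$, and has gap in $[\theta_{i-1},\theta_i)$. An item of size at most $\theta_{i-1}$ arriving during $W$ fits in $Z$, so it goes to a bin of higher priority. Under FF that bin was opened before $W$. Under BF its gap is already less than $\theta_i$.

So such an item neither opens a bin nor enters a bin opened during $W$ whose gap is still at least $\theta_i$. A bin opened during $W$ is therefore complete if it ends with gap less than $\theta_i$ and contains no item of $E_i$. ∎

**Lemma 2.** *Consider any random input of length $n$, and positive integers $\ell,K,M$ with $K^M\ell\le n$. There is a nonrandom $j\in\{0,\dots,M-1\}$ with the following property.*

*Apart from fewer than $K^M\ell$ final positions, divide the input into* windows *of length $K^{j+1}\ell$, and divide each window into $K$ equal* blocks. *Call a window* stable *if all its blocks have the same level as the window. Then the expected fraction of unstable windows is at most $Kk/M$.*

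*Proof.* Keep the longest prefix whose length is divisible by $K^M\ell$. Divide it into intervals of length $K^j\ell$, and let $a_j$ be their expected average level. Then $k\ge a_0\ge\dots\ge a_M\ge0$, so $a_j-a_{j+1}\le k/M$ for some $j$.

In every window, the average level of the blocks is at least the level of the window. In an unstable window it is larger by at least $1/K$. ∎

## 4. Proof of Theorem 2

### Upper bound

Fix $\varepsilon>0$. Choose a grid with $\theta_0=1/4$ and $\Pr(\theta_{i-1}<X_1<\theta_i)\le\varepsilon$ for all $i\ge1$.

Put $w_0(x)=x$. For $i\ge1$ and $\theta=\theta_i$, put $w_i(x)=0$ if $x<\theta$, and otherwise
$$w_i(x)=\begin{cases}1/4,& x\le(1-\theta)/2,\\ 1/2,&(1-\theta)/2<x\le1-\theta,\\ 1,&x>1-\theta.\end{cases}$$

A feasible bin has at most three items of size at least $\theta$. If it has two, neither exceeds $1-\theta$. If it has three, at most one exceeds $(1-\theta)/2$. So every feasible bin has weight at most $1$. By stationarity, $n\,\mathbb Ew_i(X_1)\le\mathbb E\,\mathrm{OPT}$ for every $i\ge0$.

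A bin that is complete at level $i$ has $w_i$-weight at least $3/4$. This is immediate for $i=0$. For $i\ge1$, a core of one item has weight $1$, a core of two items contains an item larger than $(1-\theta)/2$, and any three items of a core weigh at least $3/4$.

Take $K=\lceil1/\varepsilon\rceil$ and $M=\lceil Kk/\varepsilon\rceil$. By the $L^1$ ergodic theorem, there is $\ell\ge1/\varepsilon$ such that every interval $W$ of length at least $\ell$ satisfies
$$\mathbb E\max_i w_i(W)\le|W|\Big(\max_i\mathbb Ew_i(X_1)+\varepsilon\Big),\qquad \mathbb E\max_i v(W\cap E_i)\le2\varepsilon|W|.$$

Apply Lemma 2. By Lemma 1, a stable window $W$ opens at most
$$\tfrac43\max_iw_i(W)+5|W|/K+5\max_iv(W\cap E_i)+1$$
bins. An unstable window opens at most $|W|$. Summing gives
$$\mathbb E\,\mathcal A\le\tfrac43\mathbb E\,\mathrm{OPT}+O(\varepsilon n)+K^M\ell .$$
Since $\mathbb E\,\mathrm{OPT}\ge n\,\mathbb EX_1$ and $\varepsilon$ is arbitrary, the upper bound follows.

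### Tightness

Let $r\ge4$ with $r\equiv1\pmod 3$, and let $0<2^r\eta<1/12$. For $1\le i\le r$ put
$$a_i=\tfrac14+2^i\eta,\qquad b_i=\tfrac12-2^{i+1}\eta .$$
The triples $(b_i,a_i,a_i)$ fill $r$ bins exactly. Regroup their items into:

- the pairs $(b_i,a_{i+1})$ for $i<r$;
- the triple $(b_r,a_1,a_1)$;
- $(r-1)/3$ triples made from $a_2,\dots,a_r$.

There are $(4r-1)/3$ groups. Each has total size in $[3/4,1)$, and every item exceeds $1/4$.

Choose $\xi>0$ so that every group has total size at most $1-2\xi$. Before each group insert a *filler* of $N$ items of size $\xi/N$. Repeat this list periodically, starting at a uniformly random position. The resulting sequence is stationary and ergodic.

With probability at least $N/(N+3)$, the sequence starts in a filler. In that case both algorithms use one bin per group, and no filler after the first opens a bin. The optimum uses $r+O(r\xi)$ bins per period. Letting $N,r\to\infty$ and $\xi\to0$ gives ratios tending to $4/3$. ∎

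## 5. Weights for random order

Fix an instance $I$, an optimal packing of it, and $\theta\in(1/5,1]$. Put
$$s=\min(2\theta,1/2).$$
If an optimal bin contains exactly three items of size at least $\theta$, and all three have size at most $s$, call them a *triple*. Let $T=T(\theta)$ be the union of the triples. Call a pair $(x,y)$ *dead* if $x+y>1-\theta$.

Consider a run of the algorithm and an interval $U$ of arrivals. A *$T$-pair* consists of the first two items of a bin, provided both belong to $T$ and arrive during $U$. An item of $T$ arriving during $U$ is *counted* if one of the following holds:

- **(a)** it belongs to a $T$-pair;
- **(b)** it enters a bin whose load already exceeds $1-s$;
- **(c)** it opens a bin whose second item arrives during $U$ and exceeds $1-s$.

Let $C$ be the number of counted items and $D$ the number of dead $T$-pairs.

**Lemma 3.** *Put $(\rho,\kappa)=(9/7,1/14)$ if $\theta\le1/4$, and $(\rho,\kappa)=(5/4,1/12)$ otherwise. There is a function $w:I\to[0,1]$, vanishing on items smaller than $\theta$, with $w(I)\le\mathrm{OPT}(I)$ and the following property. In every run and for every interval $U$, the number of bins opened during $U$ that are $\theta$-complete at its end is at most*
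$$\rho\,w(U)+\kappa(4D-C).$$

*Proof.* We use two observations. First, a core consisting of two items of $T$ is a dead $T$-pair. Second:

> $(*)$ If a core contains exactly one item of $T$ and that item is counted, then the other items of the core have total size greater than $1-s$.

Indeed, that item must be counted under (b) or (c).

Items smaller than $\theta$ get weight zero and are ignored below.

**Case $\theta>1/4$.** Let $w=\omega/15$, where $\omega=5$ on $T$. For $x\notin T$, let $\omega(x)=15$ if $x>1-\theta$. Otherwise let $\omega(x)=7$ if $x\le1/2$, and $\omega(x)=8$ if $x>1/2$.

Three items in one optimal bin are each at most $1-2\theta<1/2$, so they form a triple. Two items in one optimal bin weigh at most $7+8$. Hence every optimal bin has $\omega$-weight at most $15$.

Adjust the weights by adding $1$ to each item of a dead $T$-pair and subtracting $1$ from every other counted item. The adjusted weights are nonnegative, and their sum over $U$ is $\omega(U)+4D-C$. It suffices to show that every core has adjusted weight at least $12$.

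- A core of one item weighs $15$.
- A core of two items of $T$ weighs $6+6$.
- A core of two items, exactly one in $T$, weighs at least $5+7$ if that item is not counted. By $(*)$, it weighs at least $4+8$ if that item is counted.
- A core of two items outside $T$ weighs at least $14$.
- A core of three items weighs at least $3\cdot4$.

**Case $1/5<\theta\le1/4$.** Here $s=2\theta\ge1-3\theta$. Put $\delta=1-4\theta\ge0$. Define $h(u)=0$ for $u\le0$, $h(u)=u/\delta$ for $0<u\le\delta$, and $h(u)=1$ for $u>\delta$. The following facts hold, including when $\delta=0$:

- **(h1)** If all $u_j\ge0$ and $\sum u_j\le\delta$, then $\sum h(u_j)\le1$.
- **(h2)** If $\sum u_j>\delta$, then $\sum h(u_j)\ge1$.

Let $w=\omega/9$, where $\omega=3$ on $T$, and for $x\notin T$,
$$\omega(x)=\begin{cases}2+h(x-\theta),&\theta\le x\le1-3\theta,\\ 4+h(x-2\theta),&1-3\theta<x\le1-\theta,\\ 9,&x>1-\theta.\end{cases}$$
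Every item of size at least $\theta$ satisfies $\omega(x)\ge2+h(x-\theta)$.

We first check that every optimal bin has $\omega$-weight at most $9$. This is clear for a single item or a triple. The other possibilities are as follows.

- *Two items.* Each weighs at most $5$. If one has size at most $2\theta$, it weighs at most $4$. Otherwise apply (h1) to the two numbers $x-2\theta$.
- *Three items not forming a triple.* The largest item $x$ exceeds $2\theta$, so the others, $y$ and $z$, are below $1-3\theta$. Apply (h1) to $x-2\theta$, $y-\theta$ and $z-\theta$.
- *Four items.* Each is at most $1-3\theta$. Apply (h1) to the four numbers $x-\theta$.

Now add $1/2$ to each item of a dead $T$-pair and subtract $1/2$ from every other counted item. The adjusted weights sum to $\omega(U)+(4D-C)/2$, and each item of size at least $\theta$ has adjusted weight at least $2$. It suffices to show that every core has adjusted weight at least $7$. This is clear for cores of one or four items.

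- *Two items, both in $T$.* The weight is $3.5+3.5$.
- *Two items, exactly one in $T$.* The other item exceeds $1-3\theta$, so it weighs at least $4$. This suffices if the item of $T$ is not counted. If it is counted, then by $(*)$ the other item exceeds $1-2\theta$ and weighs at least $5$.
- *Two items $x\ge y$ outside $T$.* We have $x>(1-\theta)/2\ge1-3\theta$ and $(x-2\theta)+(y-\theta)>\delta$. By (h2) the weight is at least $4+2+1$.
- *Three items, at least two in $T$.* The weight is at least $2.5+2.5+2$.
- *Three items, none counted.* The numbers $x-\theta$ sum to more than $\delta$. By (h2) the weight is at least $6+1$.
- *Three items, exactly one in $T$, which is counted.* By $(*)$ the other two satisfy $(x-\theta)+(y-\theta)>\delta$. By (h2) the weight is at least $2.5+5$. ∎

## 6. Dead pairs are rare

It remains to show that $4D-C$ has essentially nonpositive expectation. We begin with a property of the triples.

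**Lemma 4.** *At most a third of the items of $T$ exceed $(1-\theta)/2$. At most a third of the ordered pairs in $T\times T$ are dead.*

*Proof.* A triple contains at most one item larger than $(1-\theta)/2$, which gives the first statement.

For triples $P$ and $Q$, possibly equal, split $P\times Q$ into three perfect matchings. The three pair sums of a matching total at most $2$, and each is at least $2\theta$. Two dead pairs would make the total exceed $2(1-\theta)+2\theta=2$. So each matching contains at most one dead pair. ∎

The pairs formed by the algorithm are not uniform, because existing bins preferentially take small items. The next lemma shows that the items so removed, which are counted under (b) and (c), compensate for this bias.

**Lemma 5.** *Start from any packing produced by $\mathcal A$, and let $U$ be a finite sequence of further arrivals. Some positions of $U$, called* slots, *hold independent samples from a finitely supported distribution $\nu$ on $(0,s]$. The other positions hold fixed items. Define $C$ and $D$ with the slot items playing the role of $T$.*

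*Suppose that, for independent $x,y\sim\nu$,*
$$\Pr\big(x>(1-\theta)/2\big)\le p,\qquad \Pr(x+y>1-\theta)\le p .$$
*Then $(1+p)\,\mathbb ED\le p\,\mathbb EC$.*

*Proof.* For a slot $i$, the *reference run* is the run in which its item $x_i$ is replaced by an item of size $s$.

**Step 1: comparing the two runs.** If $x_i$ opens a bin, then so does the item of size $s$. If the item of size $s$ opens a bin but $x_i$ does not, then $x_i$ enters a bin of gap less than $s$ and is counted under (b).

Suppose both open a bin. While item $i$ is alone in its bin in the reference run, every other bin there has gap less than $s$. For earlier bins this holds because $s$ did not fit in them. For later bins it holds because their first item did not fit beside $s$.

Since $s\le1/2$, BF ranks all these bins above the bin of item $i$, whether that item has size $s$ or $x_i$. The ranking of FF does not depend on sizes. So, while item $i$ is alone in both runs, the runs make the same decisions, with one exception: an item $y$ with
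$$1-s<y\le1-x_i$$
may arrive. This item fits in no other bin, so it joins $x_i$ in the actual run. Then $x_i$ is counted under (c).

**Step 2: product events.** For slots $i<j$, let $G_{ij}$ be the event that, in the reference run for $i$, item $i$ opens a bin and is still alone just before $j$ arrives. On $G_{ij}$, define two subsets of the support of $\nu$:

- $P_{ij}$ is the set of values of $x_i$ for which item $i$ opens a bin and is still alone just before $j$ arrives.
- $Q_{ij}$ is the set of values of $x_j$ that would join item $i$ in the reference run.

The event $G_{ij}$ and both sets depend only on items other than $x_i$ and $x_j$. Step 1 gives three facts.

1. Slots $i,j$ form a $T$-pair if and only if $G_{ij}$ holds, $x_i\in P_{ij}$ and $x_j\in Q_{ij}$.
2. If $G_{ij}$ holds, $x_i\in P_{ij}$ and $x_j\notin Q_{ij}$, then $x_j$ is counted under (b). Indeed, it fits beside $x_i$ but goes to another existing bin, whose gap is less than $s$.
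3. If $G_{ij}$ holds and $x_i\notin P_{ij}$, then $x_i$ is counted under (b) or (c).

**Step 3: charging.** Whenever $G_{ij}$ holds, charge slot $j$ if $x_i\in P_{ij}$, and charge slot $i$ if $x_j\in Q_{ij}$. By the three facts, every charged item is counted.

No slot $t$ is charged twice. If $t$ is charged as the later slot of $(i,t)$, then item $i$ is alone in its bin just before $t$. At most one bin has load at most $1/2$, so $i$ is unique.

If $t$ is charged as the earlier slot of $(t,j)$, then $j$ is the second item of its bin in the reference run for $t$, so $j$ is unique. In this case an item of size $s$ fits in no bin just before $t$. Hence no bin then has load at most $1/2$, and $t$ is not also charged as a later slot.

Put $\alpha_{ij}=\nu(P_{ij})$ and $\beta_{ij}=\nu(Q_{ij})$. Let $d_{ij}$ be the $\nu\otimes\nu$-measure of the dead pairs in $P_{ij}\times Q_{ij}$. Conditioning in each term on all items except $x_i$ and $x_j$ gives
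$$\mathbb EC\ge\sum_{i<j}\mathbb E\big[\mathbf 1_{G_{ij}}(\alpha_{ij}+\beta_{ij})\big],\qquad \mathbb ED=\sum_{i<j}\mathbb E\big[\mathbf 1_{G_{ij}}d_{ij}\big].$$

**Step 4: comparing the terms.** We drop the indices and show $(1+p)d\le p(\alpha+\beta)$. If $\alpha\le p$, then
$$(1+p)d\le\alpha\beta+p\alpha\beta\le p\beta+p\alpha .$$
The case $\beta\le p$ is symmetric.

Otherwise $\alpha,\beta>p$. A pair of items that are both at most $(1-\theta)/2$ is not dead, and $d\le p$. Therefore
$$d\le\alpha\beta-(\alpha-p)(\beta-p)=p(\alpha+\beta)-p^2\le p(\alpha+\beta)-pd .\qquad∎$$

For $p=1/3$, the lemma gives $\mathbb E[4D-C]\le0$, as Lemma 3 requires.

## 7. Proof of Theorem 1

Take $(\rho,\theta_0)=(9/7,2/9)$ in general, and $(\rho,\theta_0)=(5/4,1/5)$ if no size lies in $(1/5,1/4]$. In both cases $1-\theta_0=1/\rho$.

Let $n=|I|$ and $V=v(I)$, so that $V\le\mathrm{OPT}\le2V+1$. Fix $\varepsilon\in(0,1/10)$ and let $V\to\infty$. Constants in $O(\cdot)$ are absolute, and those in $O_\varepsilon(\cdot)$ depend only on $\varepsilon$. All $o(\cdot)$ terms are uniform for fixed $\varepsilon$.

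### Grid and weights

Let $\theta_i$ be the least number such that the items with sizes in $(\theta_{i-1},\theta_i]$ have total size at least $\varepsilon V$. If there is no such number, let $\theta_i=1$. Stop on reaching $\theta_k=1$.

Then $k\le1/\varepsilon+1$ and $v(E_i)\le\varepsilon V$. For $i\ge1$, the number $\theta_i$ is an item size or $1$. In the restricted case it therefore exceeds $1/4$.

For $i\ge1$, let $T_i=T(\theta_i)$, and let $w_i,\kappa_i$ be given by Lemma 3. Put $w_0(x)=x$, $T_0=\emptyset$ and $\kappa_0=0$. For every $i\ge0$ we have $w_i(I)\le\mathrm{OPT}$. Also, the number of bins opened during an interval $U$ that are complete at level $i$ at its end is at most
$$\rho\,w_i(U)+\kappa_i(4D_i-C_i),\tag{2}$$
where $C_i,D_i$ are defined using $T_i$. In particular, (2) is nonnegative.

### Windows

Apply Lemma 2 with
$$K=\lceil1/\varepsilon\rceil,\qquad M=\lceil Kk/\varepsilon^2\rceil,\qquad \ell=\lceil\varepsilon^{-4}n/V\rceil .$$
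Since $n\ge V$, we have $\ell\le2\varepsilon^{-4}n/V$, so $K^M\ell\le n$ for large $V$. The expected fraction of unstable windows is at most $\varepsilon^2$.

Every window $W$ has the same expected volume $\mu=|W|V/n$, and $\varepsilon^{-4}\le\mu\le O_\varepsilon(1)$. There are at most $V/\mu$ windows.

We keep only the windows that end by position $(1-\varepsilon)n$. By (1), the rest of the input opens $O(\varepsilon V)+O_\varepsilon(1)$ bins in expectation.

If $0\le f(x)\le\min(1,5x)$, then $\operatorname{Var}f(W)\le5\mu$. Also $(k+1)\sqrt{5\mu}=O(\varepsilon\mu)$. So any family of at most $k+1$ such functions satisfies
$$\mathbb E\max_if_i(W)\le\frac{\mu}{V}\max_if_i(I)+O(\varepsilon\mu).\tag{3}$$

Fix a window $W$ with first block $J_1$ and last block $J_K$. Put $U=W\setminus J_1$ and $i=\lambda(J_1)$. The level $i$ is determined by the arrivals before $U$. The number $N(W)$ of bins opened during $W$ satisfies
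$$\begin{aligned}N(W)\le{}&\rho\,w_i(W)+\kappa_i(4D_i-C_i)\\&+2v(J_1)+5v(J_K)+5v(W\cap E_i)+2+2v(W)\mathbf 1_{\{W\text{ unstable}\}},\end{aligned}\tag{4}$$
where $C_i,D_i$ refer to $U$. For a stable window, use (1) for $J_1$, Lemma 1 for the incomplete bins, and (2) for the complete bins opened during $U$. For an unstable window, use (1) and the nonnegativity of (2).

By (3),
$$\mathbb Ew_i(W)\le\mu\,\mathrm{OPT}/V+O(\varepsilon\mu),\qquad \mathbb Ev(W\cap E_i)=O(\varepsilon\mu).$$
Each block has expected volume $\mu/K\le\varepsilon\mu$. Since $\mathbb Ev(W)^2=O(\mu^2)$, Cauchy–Schwarz shows that the last term of (4) has expectation $O(\varepsilon\mu)$ on average over all windows.

### The correction term

We claim that
$$\mathbb E\big[\kappa_i(4D_i-C_i)\big]\le O(\varepsilon\mu)+o(1).\tag{5}$$

Let $m=|T_i\cap U|$, so that $|4D_i-C_i|\le2m$. The variable $m$ is at most the number of items of size at least $1/5$ in $W$. That number is hypergeometric with mean at most $5\mu$, so its first three moments are $O_\varepsilon(1)$.

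Levels with $|T_i|\le\varepsilon V$ contribute $O(\varepsilon\mu)$ to (5). This follows from (3), applied to the indicator functions of those sets $T_i$.

For every other level, let $R_i$ be the set of items of $T_i$ that have not arrived before $U$. The items that have not arrived form a uniformly random subset of $I$ of cardinality at least $\varepsilon n$. By the quantile argument, with probability $1-o(1)$ the following hold for all these levels simultaneously:

- $|R_i|\ge\varepsilon^2V/2$;
- the size distribution functions of $R_i$ and $T_i$ differ by at most $\varepsilon$ everywhere.

The complementary event contributes $o(1)$ to (5), by Cauchy–Schwarz.

Condition on arrivals before $U$ for which both properties hold and $|T_i|>\varepsilon V$. This fixes $i$, $R_i$ and the current packing. Let $\nu$ be the size distribution of a uniform item of $R_i$.

By Lemma 4, $\nu$ satisfies the hypotheses of Lemma 5 with $p=1/3+2\varepsilon$. Indeed, replacing $T_i$ by $R_i$ in one coordinate changes the probability of a dead pair by at most $\varepsilon$.

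Condition further on which positions of $U$ hold items of $T_i$, and on the items in all other positions of $U$. The $m$ slots then hold a uniform ordered sample without replacement from $R_i$. Its total variation distance from an independent sample is at most $m^2/|R_i|$.

For an independent sample, Lemma 5 gives
$$\mathbb E[4D_i-C_i]\le\frac{3p-1}{1+p}\,\mathbb EC_i\le6\varepsilon m .$$
The true conditional expectation is therefore at most $6\varepsilon m+4m^3/|R_i|$. Taking expectations proves (5).

### Conclusion

Summing (4) over at most $V/\mu$ windows gives
$$\mathbb E\,\mathcal A(I_\sigma)\le\rho\,\mathrm{OPT}+O(\varepsilon V)+o(V).$$
Since $V\le\mathrm{OPT}$ and $\varepsilon$ is arbitrary, Theorem 1 follows. ∎

## 8. Proof of Theorem 3

We use a packing of earlier items as a template for later ones. This idea is due to Rhee and Talagrand [11], and our algorithm is a variant of the blueprint packing of [2]. We show that templates of constant size suffice in random order.

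Fix $\varepsilon\in(0,1/2)$ and a sufficiently large constant $L=L(\varepsilon)$. Call an item *big* if it exceeds $\varepsilon$, and *small* otherwise. Divide the big items, in order of arrival, into batches of $L$.

**Algorithm.**

1. When a batch is complete, compute an optimal packing of it by exhaustive search. Open an empty copy of that packing, reserving one space of the same size for each item.
2. Each item of the next batch takes the smallest unused space of this copy in which it fits. If there is none, or if the item belongs to the first batch, it gets a *private* bin.
3. Pack small items by First-Fit into the unreserved parts of the non-private bins, opening a new bin when necessary.

Since $L$ is constant, the algorithm runs in polynomial time.

**A matching bound.** Suppose the rule in step 2 assigns a multiset $X$ of items to a multiset $S$ of spaces. It leaves at most
$$\Delta(X,S)=\max_{t\ge0}\big(|X_{>t}|-|S_{>t}|\big)$$
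items unassigned, where the subscript selects the elements larger than $t$.

To see this, let $t$ be the size of the largest space left unused, or $0$ if there is none. Every unassigned item exceeds $t$. Every space larger than $t$ is used, and it is used by an item larger than $t$.

**Private bins.** Put $V=v(I)$. Let $b\le V/\varepsilon$ be the number of big items. If $b<L$, the algorithm uses at most $L+V/(1-\varepsilon)+1$ bins, so assume $b\ge L$.

Let $F(t)$ be the fraction of big items larger than $t$. Each complete batch $X$ is a uniform sample of the big items. For large $L$, the quantile argument gives
$$\mathbb E\sup_t\big||X_{>t}|-LF(t)\big|\le\varepsilon^2L .$$
The expected number of private bins is therefore at most $2L+2\varepsilon^2b\le2L+2\varepsilon V$.

**Template bins.** Let $q\le\min(b,\mathrm{OPT})$ be the optimal number of bins for the big items. For the analysis only, draw $\lceil Lq/b\rceil$ bins independently and uniformly from an optimal packing of the big items. Let $S$ be the multiset of their items.

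Then $|S_{>t}|$ has mean at least $LF(t)$ and variance at most $L/\varepsilon^2$. The quantile argument gives $\mathbb E\Delta(X,S)\le2\varepsilon^2L$ for large $L$. Since $\mathrm{OPT}(X)\le\lceil Lq/b\rceil+\Delta(X,S)$, we obtain
$$\mathbb E\big(\mathrm{OPT}(X)-Lq/b\big)^+\le3\varepsilon^2L .$$
Let $Y$ be the sum of these positive parts over all complete batches. Then $\mathbb EY\le3\varepsilon V$.

**The total.** Let $\tau$ be the last time a small item opens a bin, with $\tau=0$ if this never happens. Let $V_\tau$ be the volume of the first $\tau$ items, and let $b_\tau$ be the number of big items arriving after time $\tau$.

Just before time $\tau$, reservations and small items occupy more than $1-\varepsilon$ of every non-private bin. Each reservation is a copy of a distinct earlier big item. So at most $V_\tau/(1-\varepsilon)+1$ non-private bins are opened by time $\tau$.

After time $\tau$, the only non-private bins opened are template bins, and at most $1+b_\tau/L$ batches are completed. The number of non-private bins is thus at most
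$$\frac{V_\tau}{1-\varepsilon}+\frac{q\,b_\tau}{b}+Y+L+1 .$$

Apply Chebyshev's inequality at finitely many times and use monotonicity. This shows that $\max_t|V_t-tV/n|$ and $\max_t|b_t-(1-t/n)b|$ both have expectation $o(V)$. For every $t$,
$$\frac tn\cdot\frac{V}{1-\varepsilon}+\Big(1-\frac tn\Big)q\le\frac{\mathrm{OPT}}{1-\varepsilon}.$$
The expected total number of bins is therefore at most $(1+O(\varepsilon))\mathrm{OPT}+o(\mathrm{OPT})$. Rescaling $\varepsilon$ proves the theorem. ∎

## 9. What remains open

The exact random-order ratios of Best-Fit and First-Fit remain unknown. In our proof, only thresholds in $(1/5,1/4]$ prevent the bound $5/4$ from holding for all instances. A bound below $11/9$ would show that shuffling the input gives a better asymptotic guarantee than sorting it in decreasing order [7].
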